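\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Stable existence theorem for complex and generalized complex structures on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\bf Abstract:}
For every $n$ we construct a closed parallelizable manifold $P$ such that, for any closed $n$-manifold $M$, the product $M\times P$ admits a complex structure if and only if $M$ is stably almost complex. Every almost complex structure on $M$ becomes homotopic to an integrable one after multiplication by $P$. The complex structures come from generalized complex structures on an untwisted transitive Courant algebroid over the product of $M$ with a sphere, whose quadratic Lie algebra depends only on $n$.

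\section{Introduction}

Generalized complex geometry \cite{H,gualtieri} studies complex structures on Courant algebroids. The basic transitive Courant algebroids over a manifold $\Sigma$ are the untwisted ones, $T\Sigma\oplus T^{*}\Sigma\oplus(\Sigma\times\mathfrak g)$, where $\mathfrak g$ is a quadratic Lie algebra.

For compact semisimple $\mathfrak g$, Cort\'es and David \cite{darboux} found the local normal forms of regular generalized complex structures. Their theorem connects Gualtieri's Darboux theorem with the invariant complex structures of Samelson and Wang on compact Lie groups \cite{samelson,wang}. In \cite{components} they turned to global questions and constructed examples over symplectic and complex manifolds. The subject of the present paper is global existence under a purely topological hypothesis. We treat this problem for the following class of structures, which leads back to ordinary complex manifolds.

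\begin{defn}\label{def-type}
Let $K$ be a connected Lie group with Lie algebra $\mathfrak k$. An almost complex structure $I$ on $K\times\Sigma$ is \textup{\textsf{invariant}} if the left translations of $K$ preserve it. If $I$ is invariant and integrable, then $I\oplus(-I^{*})$ defines a generalized complex structure on the untwisted Courant algebroid over $\Sigma$ with $\mathfrak g=\mathfrak k\ltimes\mathfrak k^{*}$. We say that such a structure is \textup{\textsf{of complex type}}.
\end{defn}

For trivial $K$ the existence problem is the classical one. There are closed almost complex $4$-manifolds with no complex structure \cite{vdv}, and Yau asked whether every closed almost complex manifold of dimension at least six has one \cite[Problem 52]{yau}. Complex structures were recently constructed on $\Sph^{6}$ \cite{alpoge,engel} and on $\Sph^{2}\times\Sph^{4}$ \cite{gfl}. Compact complex manifolds are known to realize all finitely presented fundamental groups \cite{taubes} and arbitrary torsion in homology \cite{bm}. The earlier result closest to ours is the theorem of Brender \cite{brender} that, for $M$ almost complex and $k$ large, the open manifold $M\times\R^{2k}$ is complex.

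It is natural to ask whether $\R^{2k}$ can be replaced by a \emph{closed} manifold. We show that it can, that the closed factor can be chosen to depend only on $\dim M$, and that the homotopy class of the almost complex structure can be prescribed. To our knowledge the question was open even for a factor depending on $M$.\\

{\bf Structure of the paper.}
Section \ref{prelim} fixes the conventions and identifies the topological obstruction.

In Section \ref{groups} we show that, for a class of groups $K$ defined over $\Q$, an invariant complex structure on $K\times\Sigma$ yields a complex structure on the product of $\Sigma$ with a closed manifold. The lattices are built from units of a cubic field, as for Inoue surfaces \cite{inoue} and Oeljeklaus--Toma manifolds \cite{ot}.

In Section \ref{flow} we study a periodic gradient flow on $\R^{d}$, which is part of a totally hyperbolic action in the sense of \cite{zm}. Any closed cooriented hypersurface becomes transverse to it after a dilation and an isotopy. Hypersurfaces transverse to suitable lifts of the flow carry generalized complex structures of complex type. Producing complex structures on transversals is a familiar method, see e.g.\ \cite{bm}.

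Section \ref{bundles} contains the main step. We realize an arbitrary topological complex vector bundle as the fastest growing subbundle of an algebraic lift of the flow (Proposition \ref{fast}). This is what allows an arbitrary tangent bundle. We also use Cox's homogeneous coordinates \cite{cox} and quotients of affine spaces by non-reductive groups, in the spirit of \cite{dg}.

In Section \ref{proof} we turn this subbundle into a repeller in a Grassmann bundle (compare \cite{selgrade}) and take the boundary of a neighborhood of the repeller as the transversal. The result is:

\begin{thm}\label{main-thm}
For every $n\geq1$ there are an integer $k$, a connected Lie group $K$ and a closed parallelizable manifold
$$P=\Sph^{k}\times C\times S,$$
where $C$ is a product of unitary groups and $S$ is a solvmanifold, with the following properties. Let $M$ be any closed stably almost complex $n$-manifold.
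\begin{enumerate}
\item The untwisted Courant algebroid over $M\times\Sph^{k}$ with quadratic Lie algebra $\mathfrak k\ltimes\mathfrak k^{*}$ has a generalized complex structure of complex type.
\item The closed manifold $M\times P$ has a complex structure.
\item If $n$ is even, $P$ has an almost complex structure $J_{P}$, independent of $M$ and with $(TP,J_{P})$ trivial, such that $J\oplus J_{P}$ is homotopic to a complex structure on $M\times P$ for every almost complex structure $J$ on $M$.
\end{enumerate}
\end{thm}

In Section \ref{consequences} we deduce the corollary below and prove a sharper statement for stably parallelizable manifolds.

\begin{cor}\label{main-cor}
For a closed manifold $M$ the following are equivalent:

A) $M$ is stably almost complex;

B) $M$ is a smooth direct factor of a compact complex manifold;

C) $M$ is a smooth direct factor of a closed manifold over which some untwisted Courant algebroid has a generalized complex structure.
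\end{cor}

\begin{thm}\label{par-thm}
For every $n\geq1$ there are a solvable Lie group $K$ of dimension $3n+4$ and a solvmanifold $S$ of dimension $7n+8$ such that, for every closed stably parallelizable $n$-manifold $M$, the manifold $K\times M$ has an invariant complex structure and $M\times S$ has a complex structure. Consequently, every closed manifold is the base of a smooth fiber bundle whose total space is a compact complex manifold.
\end{thm}

Theorem \ref{main-thm} does not decide Yau's problem, which concerns $M$ itself. It shows that any obstruction to integrability must vanish after multiplication by $P$. We do not know whether the sphere can be omitted in general. Our quadratic Lie algebras are not semisimple, and the standing assumptions of \cite{darboux} on $\mathfrak g$ are not imposed.

The appendix contains two elementary lemmas on polynomials.

\section{Preliminary material}\label{prelim}

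Manifolds are smooth, non-empty and, unless stated otherwise, Hausdorff. A complex structure on a manifold is always integrable. A solvmanifold is a compact quotient of a simply connected solvable Lie group by a discrete subgroup. We denote a vector space and the corresponding trivial bundle by the same symbol.

An $n$-manifold $M$ is \textsf{stably almost complex} if $TM\oplus\R^{j}$ is a complex vector bundle for some $j$. One can then take
\begin{equation}\label{rank}
j=2r-n\in\{1,2\},\qquad r:=\lfloor n/2\rfloor+1 .
\end{equation}
Indeed, a complex vector bundle on $M$ is stably isomorphic to one of rank $r$, and stably isomorphic real bundles of rank $2r>n$ are isomorphic.

The untwisted Courant algebroid $E=T\Sigma\oplus T^{*}\Sigma\oplus(\Sigma\times\mathfrak g)$ is the product of the generalized tangent bundle with $\mathfrak g$. Its anchor is the projection to $T\Sigma$ and its scalar product is
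$$\langle X+\alpha+a,Y+\beta+b\rangle=\tfrac12(\alpha(Y)+\beta(X))+\langle a,b\rangle_{\mathfrak g}.$$
The bracket is the usual Dorfman bracket on sections of $T\Sigma\oplus T^{*}\Sigma$ and the Lie bracket on constant sections of $\Sigma\times\mathfrak g$. Sections of these two kinds commute.

The left-invariant vector fields and $1$-forms on a Lie group $K$ form, under the Dorfman bracket, the quadratic Lie algebra $\mathfrak k\ltimes\mathfrak k^{*}$. For this $\mathfrak g$, the sections of $E$ with their bracket are therefore the invariant sections of the generalized tangent bundle of $K\times\Sigma$. This justifies Definition \ref{def-type}. We identify invariant almost complex structures on $K\times\Sigma$ with complex structures on the vector bundle $\mathfrak k\oplus T\Sigma$ over $\Sigma$.

\begin{lem}\label{necessary}
If an untwisted Courant algebroid $E$ over $\Sigma=M\times M'$ has a generalized almost complex structure, then $M$ is stably almost complex.
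\end{lem}

\begin{proof}
The structure makes $E$ a pseudo-Hermitian bundle, so $E$ has a maximal positive definite subbundle which is complex. All maximal positive definite subbundles are isomorphic as real bundles. One of them is isomorphic to $T\Sigma\oplus\mathfrak g_{+}$, where $\mathfrak g_{+}\subset\mathfrak g$ is maximal positive definite. It remains to restrict to a slice $M\times\{p\}$.
\end{proof}

\section{Admissible groups and compact quotients}\label{groups}

We regard $\CC$ as a real vector space with rational points $\Q(\sqrt{-1})$. In this way $\mathrm{GL}_{e}(\CC)$ is the group of real points of an algebraic group over $\Q$.

\begin{defn}
An \textup{\textsf{admissible group}} is a semidirect product $(T\times H)\ltimes U$, where $T$ is a finite product of copies of $\R_{>0}$, $H$ is a finite (possibly empty) product of groups $\mathrm{GL}_{e}(\CC)$, $U$ is the group of real points of a unipotent algebraic group over $\Q$, and the action of $T\times H$ on $U$ is algebraic and defined over $\Q$.
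\end{defn}

\begin{ass}\label{rational}{\rm
All affine actions and all real or complex linear representations of admissible groups are assumed to be real algebraic and defined over $\Q$. Equivariant polynomial maps are also assumed to be defined over $\Q$. In particular, the semidirect product of an admissible group with a representation is admissible.}
\end{ass}

\begin{prop}\label{compact}
Let $K=(T\times H)\ltimes U$ be admissible and let $C\subset H$ be the product of the unitary groups. There is a solvmanifold $S$, depending only on $K$, such that every invariant almost complex structure $I$ on $K\times\Sigma$ induces an almost complex structure $\hat I$ on $\Sigma\times C\times S$. Moreover:

i) $\hat I$ depends continuously on $I$ and is integrable if $I$ is;

ii) if $(\mathfrak k\oplus T\Sigma,I)$ is a trivial complex bundle, then so is the tangent bundle of $(\Sigma\times C\times S,\hat I)$;

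iii) if $(M,J)$ is an almost complex manifold, then the structure $J\oplus I$ over $M\times\Sigma$ induces $J\oplus\hat I$.
\end{prop}

\begin{proof}
Let $T'\cong(\R_{>0})^{l}$ be the product of $T$ with the positive diagonal matrices in $H$. Let $N$ be the unipotent group generated by $U$ and the upper unitriangular matrices in $H$. By the Iwasawa decomposition, multiplication $N\times T'\times C\to K$ is a diffeomorphism.

Choose a rational basis of the Lie algebra of $N$ consisting of weight vectors for $T'$, and identify $N$ with $\R^{m}$ by the exponential map. After multiplying the basis by a suitable integer, the Campbell--Hausdorff product is a polynomial with integer coefficients. For every commutative ring $\mathcal R$ it defines a group $N(\mathcal R)=\mathcal R^{m}$, on which $(\mathcal R^{\times})^{l}$ acts by automorphisms.

Let $\vartheta^{3}=\vartheta+1$. Then $\vartheta$ is a unit of $\Z[\vartheta]$, with a real conjugate $\vartheta_{1}>1$ and a non-real conjugate $e^{\beta}$. These embed $\Z[\vartheta]$ as a lattice in $\R\times\CC$. Let $(\vartheta_{1}^{s_{1}},\ldots,\vartheta_{1}^{s_{l}})\in T'$ act on $N(\CC)$ through $(e^{\beta s_{1}},\ldots,e^{\beta s_{l}})$, and put
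$$\hat S:=(N\times N(\CC))\rtimes T',\qquad \Lambda:=N(\Z[\vartheta])\rtimes(\vartheta_{1}^{\Z})^{l}.$$
The subgroup $N(\Z[\vartheta])\subset N\times N(\CC)$ is discrete and lies in no proper connected closed subgroup. By Malcev's criterion \cite[Theorem 2.1]{rag} it is cocompact. Hence $S:=\Lambda\backslash\hat S$ is a solvmanifold, of dimension $l+3m$.

The group $\hat S$ acts on $K\times\Sigma\times N(\CC)$ by
$$(u,u',t)\cdot(g,p,z)=(utg,\ p,\ u'\,t(z)).$$
This action preserves the product of $I$ with the complex structure of $N(\CC)$. It has the global slice $C\times\Sigma\times\{1\}$, so it identifies $K\times\Sigma\times N(\CC)$ with $\hat S\times C\times\Sigma$. Dividing by $\Lambda$ we obtain $\hat I$. Claims i) and iii) are immediate. For ii), choose a complex frame along the slice and extend it by $\hat S$.
\end{proof}

\section{The cubical flow}\label{flow}

The \textsf{cubical flow} $\varphi_{t}$ on $\R^{d}$ is the flow of
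$$\xi:=\frac1\pi\sum_{i=1}^{d}\sin(\pi x_{i})\frac{\partial}{\partial x_{i}} .$$
Its set of fixed points is $\Z^{d}$. The functions $w_{i}=\tan(\pi x_{i}/2)$ satisfy $w_{i}\circ\varphi_{t}=e^{t}w_{i}$.

\subsection{Transverse hypersurfaces}

\begin{prop}\label{transverse}
Let $\Sigma$ be a closed $(d-1)$-manifold and $\iota:\Sigma\times[-1,1]\to\R^{d}$ an immersion. For every sufficiently large $\lambda$ there is a hypersurface in $\Sigma\times(-1,1)$, isotopic to $\Sigma\times\{0\}$, which the vector field $(\lambda\iota)^{*}\xi$ crosses transversally towards the side containing $\Sigma\times\{1\}$.
\end{prop}

\begin{proof}
Let $h$ be the projection to $[-1,1]$ and let $h_{,i}$ be its partial derivatives in the local coordinates $\iota$. Choose $\varepsilon>0$ with $\max_{i}|h_{,i}|>\varepsilon$ everywhere. Choose smooth functions $\nu_{i}$ which vanish where $|h_{,i}|\leq\varepsilon$ and have the sign of $h_{,i}$ elsewhere. From now on we use the local coordinates $x=\lambda\iota$. The vector field $\nu=\sum\nu_{i}\,\partial/\partial x_{i}$ satisfies $\nu(h)>0$.

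Put $Q=\Sigma\times[-\frac12,\frac12]$. If $\lambda$ is large, every $q\in Q$ has a neighborhood $Q_{q}$ which $x$ maps diffeomorphically onto the cube of side $6$ centered at $x(q)$, and on which $h$ varies by less than $\frac14$ and each $h_{,i}$ by less than $\varepsilon$. Call a point a vertex if all its coordinates are even integers. There are finitely many vertices. After adding to $h$ a constant of modulus less than $\frac14$, we may assume that $h$ vanishes at none of them.

For a point $c\in Q_{q}$ with integer coordinates and $|c_{i}-x_{i}(q)|<1$ for all $i$, put
$$H(c):=\max\{h(b)\mid b\in Q_{q}\text{ is a vertex and }|b_{i}-c_{i}|\leq1\text{ for all }i\}\neq0.$$
Let $(\chi_{m})_{m\in\Z}$ be a smooth partition of unity on $\R$ such that $\chi_{m}>0$ exactly on $(m-1,m+1)$ and $\chi_{m+1}'>0$ on $(m,m+1)$. Define a smooth function on $Q$ by
$$\tilde h(q):=\sum_{c}H(c)\prod_{i}\chi_{c_{i}}(x_{i}(q)).$$
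Then $\partial\tilde h/\partial x_{i}=0$ where $x_{i}\in\Z$, while for $m<x_{i}<m+1$
\begin{equation}\label{partial}
\frac{\partial\tilde h}{\partial x_{i}}=\chi_{m+1}'(x_{i})\sum_{c:\,c_{i}=m}\bigl(H(c+e_{i})-H(c)\bigr)\prod_{l\neq i}\chi_{c_{l}}(x_{l}).
\end{equation}
The difference $H(c+e_{i})-H(c)$ is non-negative for even $m$ and non-positive for odd $m$. Hence all terms of $\xi(\tilde h)$ are non-negative. If $\xi(\tilde h)(q)=0$, then $H$ takes the same value at all $c$ which contribute to $\tilde h(q)$, so that $\tilde h(q)\neq0$. Thus
\begin{equation}\label{positive}
\xi(\tilde h)>0\quad\text{on }\{\tilde h=0\}.
\end{equation}

If $\nu_{i}(q)>0$, then $h$ increases with $x_{i}$ on $Q_{q}$, and all differences in (\ref{partial}) are non-negative. If $\nu_{i}(q)<0$, they are non-positive. Therefore $\nu(\tilde h)\geq0$.

For $0<t\leq1$ the function $h_{t}=th+(1-t)\tilde h$ satisfies $\nu(h_{t})>0$ and has the sign $\pm$ on $\Sigma\times\{\pm\frac12\}$. The sets $\{h_{t}=0\}$ thus form a smooth family of closed hypersurfaces, all isotopic to $\Sigma\times\{0\}$. By (\ref{positive}) and the compactness of $Q$, we have $\xi(h_{t})>0$ on $\{h_{t}=0\}$ when $t$ is small.
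\end{proof}

\subsection{Affine models}

\begin{defn}
An \textup{\textsf{affine model}} $(G,\tau,V,\Omega)$ of the cubical flow consists of

i) an admissible group $G$, a surjective Lie group homomorphism $\tau:G\to\R$ with kernel $G_{0}$, and an affine action of $G$ on a real vector space $V$;

ii) a $G$-manifold $\Omega$, an equivariant local diffeomorphism $\delta:\Omega\to V$, and a map $\mathrm{pr}:\Omega\to\R^{d}$ which is a principal $G_{0}$-bundle and satisfies $\mathrm{pr}(g\omega)=\varphi_{\tau(g)}(\mathrm{pr}\,\omega)$.
\end{defn}

Fix an affine model and a smooth action of $G$ by biholomorphisms on a complex manifold $Z$. The group $G/G_{0}=\R$ acts on $Y:=(\Omega\times Z)/G_{0}$ by a flow which covers $\varphi_{t}$. We denote its generator by $\xi_{Y}$. A section $s$ of $\mathrm{pr}$ identifies $Y$ with $\R^{d}\times Z$. Using the linear part of the affine action, form the admissible group $K:=G\ltimes V$ and its subgroup $K_{0}:=G_{0}\ltimes V$. Fix $\zeta\in\mathrm{Lie}(G)$ with $d\tau(\zeta)=1$, so that $\mathfrak k=\mathfrak k_{0}\oplus\R\zeta$.

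\begin{lem}\label{complexify}
The bundle $\mathfrak k_{0}\oplus TY$ has a complex structure $I_{Y}$, for which it is isomorphic to $V^{\CC}\oplus TZ$, with the following property. For every immersed hypersurface $f:\Sigma\to Y$ transverse to $\xi_{Y}$ there is an isomorphism
$$\mathfrak k\oplus T\Sigma\to\mathfrak k_{0}\oplus f^{*}TY$$
which pulls $I_{Y}$ back to an invariant complex structure on $K\times\Sigma$. It equals $\mathrm{Id}\oplus df$ on $\mathfrak k_{0}\oplus T\Sigma$ and maps $\zeta$ to a vector with $TY$-component $\xi_{Y}$.
\end{lem}

\begin{proof}
Give $X=\Omega\times V\times Z$ the complex structure pulled back by the local diffeomorphism
$$X\to V^{\CC}\times Z,\qquad(\omega,v,z)\mapsto(\delta(\omega)+\sqrt{-1}\,v,\ z).$$
Let $G$ act on $X$ diagonally, through the linear part on $V$, and let $V$ act by translations of the second factor. This is an action of $K$ by biholomorphisms, since it covers a complex affine action on $V^{\CC}$. The projection $X\to Y$ is a principal $K_{0}$-bundle with the section $\tilde s(x,z)=(s(x),0,z)$, and it maps the fundamental vector field of $\zeta$ to $\xi_{Y}$. We define $I_{Y}$ by $\mathfrak k_{0}\oplus TY\cong\tilde s^{*}TX$.

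Consider the equivariant map $K\times\Sigma\to X$, $(g,p)\mapsto g\,\tilde s(f(p))$. Its differential along $\{1\}\times\Sigma$ has the stated form and is invertible by transversality. So the map is a local diffeomorphism, and we pull back the complex structure of $X$.
\end{proof}

A \textsf{flow bundle} is a complex vector bundle on $\R^{d}$ together with a lift of $\varphi_{t}$ to a fiberwise linear flow. A complex representation $A$ of $G$ defines the flow bundle $\underline A=(\Omega\times A)/G_{0}$. An equivariant polynomial map $V\to\Hom_{\CC}(A',A)$ defines a morphism $\underline A'\to\underline A$.

\begin{lem}\label{resolution}
Let $(G,\tau,V,\Omega)$ be an affine model and
$$0\to\underline A_{m}\to\cdots\to\underline A_{0}\to\mathcal E\to0$$
an exact sequence of flow bundles in which $\underline A_{i}\to\underline A_{i-1}$ is given by an equivariant polynomial map $B_{i}$. Then $\mathcal E\cong\underline A$ for an affine model $(G',\tau',V',\Omega')$ and a complex representation $A$ of $G'$. The data $(G',\tau',V',A)$ depend only on $(G,\tau,V)$ and the $(A_{i},B_{i})$.
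\end{lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Lemma \ref{linearize}, applied to $B_{m}$, gives an equivariant affine map $\tilde B:V\to\Hom(\tilde A',\tilde A)$ with injective values on $\delta(\Omega)$. It also gives maps $p(v):\tilde A\to A_{m-1}$ which identify the cokernels of $\tilde B(v)$ and $B_{m}(v)$. Put $e=\dim A_{m-1}-\dim A_{m}$ and
$$V':=V\times\Hom(\CC^{e},\tilde A),\qquad G':=(G\times\mathrm{GL}_{e}(\CC))\ltimes\Hom(\CC^{e},\tilde A').$$
The group $G'$ is admissible. It acts on $V'$ by
$$(g,h)\cdot(v,\phi)=(gv,\,g\phi h^{-1}),\qquad u\cdot(v,\phi)=(v,\,\phi+\tilde B(v)u),$$
and this action is affine because $\tilde B$ is affine. Let $\tau'$ be the pullback of $\tau$. Let $\Omega'$ be the open set of those $(\omega,\phi)\in\Omega\times\Hom(\CC^{e},\tilde A)$ for which $\phi$ induces an isomorphism onto the cokernel of $\tilde B(\delta(\omega))$. The kernel of $\tau'$ acts simply transitively on the fibers of the surjective submersion $\Omega'\to\R^{d}$, so we have an affine model.

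The representations $A_{i}$ define the same flow bundles in both models. The map $p(v)\phi$ identifies $\underline{\CC^{e}}$ with the cokernel of $\underline A_{m}\to\underline A_{m-1}$. For $m=1$ this proves the claim. For $m\geq2$, the polynomial $B_{m-1}B_{m}$ vanishes on the open set $\delta(\Omega)$, hence everywhere. So the polynomial map $(v,\phi)\mapsto B_{m-1}(v)p(v)\phi$ is $G'$-equivariant. It gives a shorter exact sequence $0\to\underline{\CC^{e}}\to\underline A_{m-2}\to\cdots$ of the same kind.
\end{proof}

\section{Algebraic lifts of the cubical flow}\label{bundles}

\subsection{Graphs and algebraic bundles}

Let $\Gamma$ be a finite directed graph, which we identify with the set of its vertices and edges. An edge $m$ goes from the vertex $m_{-}$ to the vertex $m_{+}$. Put $\epsilon(m)=1$ for vertices and $\epsilon(m)=-1$ for edges. We attach three spaces to $\Gamma$.

\begin{enumerate}
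\item For $m\in\Gamma$ let $\mathbf L_{m}=\operatorname{Spec}\Q[w^{\epsilon(m)}]$. Gluing all these affine lines along $\operatorname{Spec}\Q[w,w^{-1}]$ gives a smooth irreducible curve $\mathbf L$, in general not separated. It is a projective line with one point $w=0$ for each vertex and one point $w=\infty$ for each edge.

\item Take disjoint copies $O_{m}$ of the real lines $\mathbf L_{m}(\R)$. For each edge $m$, glue $O_{m}$ to $O_{m_{-}}$ along $\{0<w<\infty\}$ and to $O_{m_{+}}$ along $\{-\infty<w<0\}$. This gives a $1$-manifold $\mathcal T$, in general not Hausdorff, with a local diffeomorphism $\mathcal T\to\mathbf L(\R)$ and the flow $w\mapsto e^{t}w$. The charts $O_{v}$ of the vertices are pairwise disjoint, and they cover $\mathcal T$ except for the origins of the charts of the edges.

\item Let $|\Gamma|$ be the geometric realization, with each edge parametrized by $x\in[0,2]$. The formula $w=\tan(\pi x/2)$ defines a continuous map $|\Gamma|\to\mathcal T$, which sends an open edge $m$ homeomorphically onto $O_{m}$ and a vertex $v$ to the origin of $O_{v}$.
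\end{enumerate}

A \textsf{path} is a continuous map $\ell:\R\to|\Gamma|$ which runs through one edge, with this parametrization, on each interval $[2a,2a+2]$, $a\in\Z$. Applying it to each coordinate gives a map $\R^{d}\to|\Gamma|^{d}$, also denoted by $\ell$. The composition $\R^{d}\to\mathcal T^{d}$ is a local diffeomorphism which intertwines the cubical flow with the diagonal flow.

Put $\mathbf Y=\mathbf L^{d}$, with the action $w_{i}\mapsto tw_{i}$ of $\mathbb G_{m}$. For $c\in\Gamma^{d}$ we have the charts $\mathbf Y_{c}=\prod\mathbf L_{c_{i}}$ and $O_{c}=\prod O_{c_{i}}$, and the open cell $\sigma_{c}\subset|\Gamma|^{d}$. We also write $c$ for the origins of these charts and for the center of the cell. The prime divisor of $\mathbf Y$ on which the $i$-th component is the origin of $\mathbf L_{m}$ is denoted by $D_{i,m}$.

\begin{defn}
An \textup{\textsf{algebraic bundle}} is a $\mathbb G_{m}$-equivariant vector bundle $\mathcal E$ on $\mathbf Y$, defined over $\Q(\sqrt{-1})$. Its \textup{\textsf{weights}} at $c\in\Gamma^{d}$ are the weights of $\mathbb G_{m}$ on the fiber $\mathcal E_{c}$.
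\end{defn}

An algebraic bundle pulls back to a complex vector bundle with a linear flow on $\mathcal T^{d}$ and, along any path, to a flow bundle on $\R^{d}$. We keep the symbol $\mathcal E$ for these pullbacks.

\begin{prop}\label{cox}
For every algebraic bundle $\mathcal E$ there are data $(G,\tau,V)$ and a complex representation $A$ of $G$ with the following property. For every path there is an affine model $(G,\tau,V,\Omega)$ in which the flow bundle $\mathcal E$ is isomorphic to $\underline A$.
\end{prop}

\begin{proof}
Consider the affine space with coordinates $u_{i,m}$, $1\leq i\leq d$, $m\in\Gamma$, and let $V$ be its set of real points. Put $w_{i}(u)=\prod_{m}u_{i,m}^{\epsilon(m)}$. In the diagonal torus consider the split subtori
$$\mathbf T=\{w_{1}=\cdots=w_{d}\},\qquad\mathbf T_{0}=\{w_{1}=\cdots=w_{d}=1\}.$$
On $\mathbf U_{c}=\{u\mid u_{i,m}\neq0\text{ for }m\neq c_{i}\}$ the functions $w_{i}^{\epsilon(c_{i})}$ define a trivial principal $\mathbf T_{0}$-bundle $\mathbf U_{c}\to\mathbf Y_{c}$. These glue to a principal bundle $\mathbf U=\bigcup_{c}\mathbf U_{c}\to\mathbf Y$, which is equivariant for $w_{1}:\mathbf T\to\mathbb G_{m}$.

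Let $T$ be the identity component of $\mathbf T(\R)$ and $\tau=\log w_{1}$. A path gives a local diffeomorphism $\R^{d}\to\mathbf Y(\R)$. The pullback of $\mathbf U(\R)$ is a trivial principal $\mathbf T_{0}(\R)$-bundle over $\R^{d}$. If $\Omega$ is one of its connected components, then $(T,\tau,V,\Omega)$ is an affine model.

The pullback of $\mathcal E$ to the quasi-affine variety $\mathbf U$ is generated by finitely many $\mathbf T$-homogeneous sections. They span a module over $\Q(\sqrt{-1})[u]$, graded by the characters of $\mathbf T$, whose sheaf restricts to this pullback. The grading is positive, because $\mathbf T$ contains the scalars. By Hilbert's syzygy theorem the module has a finite resolution by finitely generated graded free modules. Over $\mathbf U$ this is a bounded exact sequence of vector bundles, hence it is exact in every fiber. Its free terms are given by representations of $\mathbf T$ and its differentials by equivariant polynomial maps, all independent of the path. We pull it back to $\Omega$, divide by $\ker\tau$ and apply Lemma~\ref{resolution}.
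\end{proof}

\subsection{Subbundles of highest weight}

We shall use three elementary constructions.

\emph{Line bundles.} Let $\mathcal O\{a\}$ be the trivial line bundle of weight $a$. We linearize $\mathcal O(D_{i,m})$ so that its canonical section is invariant. Its weight at $c$ is then $\epsilon(m)$ if $c_{i}=m$, and $0$ otherwise.

\emph{Coframes.} A rational section of $\mathcal E^{*}$ is called a \textsf{form of weight $a$} if it is equivariant as a map $\mathcal E\to\mathcal O\{a\}$. The module of sections of $\mathcal E^{*}$ over the affine chart $\mathbf Y_{c}$ is graded by the weight. So there are forms, regular on $\mathbf Y_{c}$ and each of some weight, which give a basis of $\mathcal E_{c}^{*}$. We call them a \textsf{coframe at $c$}. They give a basis on an invariant open neighborhood of $c$, in particular on $\sigma_{c}$.

\emph{An auxiliary bundle on $\mathbf L$.} Assume that $m_{-}\neq m_{+}$ for all edges, and let $s\geq2$ be an integer. Over $\{w\neq0,\infty\}$ take the trivial bundle with fiber coordinates $g_{v}$ of weight $0$, one for each vertex $v$, and put $g=\sum_{v}g_{v}$. Extend it to an equivariant bundle $\mathcal G$ on $\mathbf L$ by declaring the following forms to be a frame of $\mathcal G^{*}$ over $\mathbf L_{m}$:
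$$
\begin{array}{lll}
g_{m},&w^{-s}g_{v}\ \ (v\neq m)&\text{if $m$ is a vertex},\\[2pt]
g,&w^{-s}g_{v}\ \ (v\neq m_{-})&\text{if $m$ is an edge}.
\end{array}
$$
At each fixed point, the weight $0$ occurs once and all other weights equal $-s$. Let $\gamma$ be the section of $\mathcal G$ over $\mathcal T$ which, on the chart $O_{v}$ of a vertex, has $g_{v}(\gamma)=1$ and $g_{v'}(\gamma)=0$ for $v'\neq v$. On the chart of an edge, with coordinate $y=1/w$, its first component is $1$ and each of the others equals $0$ or $y^{s}$ on each side of the origin. So $\gamma$ extends to an invariant, nowhere vanishing section of class $C^{1}$, which spans the highest weight space at every fixed point. We record two properties.
\begin{itemize}
\item[(G1)] For a vertex $m$, the form $g_{m}$ is regular on $\mathbf L_{m}$ and satisfies $g_{m}(\gamma)=1$ on $O_{m}$. It vanishes to order $s$ at the origin of $\mathbf L_{v}$ for every vertex $v\neq m$.
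\item[(G2)] For an edge $m$, the forms $g$ and $g'_{m}:=w^{-s}(g_{m_{-}}-g_{m_{+}})$ are regular on $\mathbf L_{m}$ and have weights $0$ and $-s$. On $O_{m}$ they satisfy $g(\gamma)=1$ and $g'_{m}(\gamma)=\sgn(y)y^{s}$.
\end{itemize}

For a subcomplex $L\subset|\Gamma|^{d}$ let $O(L)\subset\mathcal T^{d}$ be the union of the charts $O_{c}$ with $c\in L\cap\Gamma^{d}$. It is open and invariant, and it contains the image of $L$.

\begin{prop}\label{fast}
Assume that $\Gamma$ has no loops. Let $\eta$ be a topological complex vector bundle of rank $r\geq1$ on a subcomplex $L\subset|\Gamma|^{d}$. There are an algebraic bundle $\mathcal E$ and a flow-invariant complex subbundle $F\subset\mathcal E|_{O(L)}$ of class $C^{1}$ such that

A) $F_{c}$ is the highest weight space of $\mathcal E_{c}$ for every $c\in L\cap\Gamma^{d}$;

B) the pullback of $F$ to $L$ is isomorphic to $\eta$.
\end{prop}

\begin{proof}
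The direction of a cell $\sigma_{c}$ is the set of those $i$ for which $c_{i}$ is an edge. We list the subsets of $\{1,\ldots,d\}$ in order of non-decreasing cardinality and attach the cells of $L$ one direction at a time. Over the $0$-skeleton we take $F=\mathcal E=\mathcal O^{\oplus r}$.

Let $\mathsf I\neq\emptyset$ and suppose that $(\mathcal E,F)$ has been found for the subcomplex $L'$ formed by the cells of $L$ whose direction precedes $\mathsf I$. Let $\mathsf Z$ be the set of centers of the cells of $L$ with direction $\mathsf I$, and let $L''$ be the union of $L'$ with these cells. By the choice of the order,
\begin{equation}\label{earlier}
\text{for every }b\in L'\cap\Gamma^{d}\text{ there is }i\in\mathsf I\text{ such that $b_{i}$ is a vertex.}
\end{equation}
For $c\in\mathsf Z$ we use on $O_{c}\cong\R^{d}$ the coordinates $y=(1/w_{i})_{i\in\mathsf I}$ and $z=(w_{i})_{i\notin\mathsf I}$. The flow is $(y,z)\mapsto(e^{-t}y,e^{t}z)$, and $\sigma_{c}$ is identified with $\{z=0\}$. Since $L'$ contains the proper faces of $\sigma_{c}$, (\ref{earlier}) gives $O_{c}\cap O(L')=\{y\neq0\}$. The set $O(L'')$ is the disjoint union of $O(L')$ and the sets $\{y=0\}\subset O_{c}$, $c\in\mathsf Z$. Put $S_{c}=\{|y|=1,\ z=0\}\subset\sigma_{c}$.

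\medskip
\emph{Step 1: algebraic approximation of the clutching functions.}
For each $c\in\mathsf Z$ choose a coframe $(\phi_{c,\alpha})$ of $\mathcal E$ at $c$, with weights $a_{c,\alpha}$. Choose $s\geq2$ such that all these forms have poles of order at most $s-2$ along all divisors $D_{i,m}$. Let $(\mathcal G_{i},\gamma_{i})$ be the pullback of $(\mathcal G,\gamma)$ from the $i$-th factor, and put
$$\mathcal E_{1}=\mathcal E\otimes\mathcal G_{1}\otimes\cdots\otimes\mathcal G_{d},\qquad F_{1}=F\otimes\gamma_{1}\otimes\cdots\otimes\gamma_{d}\cong F.$$
This pair again satisfies A) and B) over $L'$. As $L'$ is a deformation retract of $L''\setminus\mathsf Z$, the isomorphism in B) extends to an isomorphism $\theta:F_{1}\to\eta$ over $L''\setminus\mathsf Z$. We trivialize $\eta$ over each $\sigma_{c}$, $c\in\mathsf Z$, so that $\theta$ takes values in $\CC^{r}$ there.

We claim that there are an integer $q$ and, for each $c\in\mathsf Z$, an $r$-tuple $\Theta_{c}$ of forms of weight $-q$ on $\mathcal E_{1}$, regular on $\mathbf Y_{c}$, such that
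\begin{itemize}
\item[(i)] $\Theta_{c}$ vanishes to order at least $2$ along $D_{i,m}$ whenever $i\notin\mathsf I$ and $m\neq c_{i}$ is a vertex;
\item[(ii)] $(1-t)\theta+t\,\Theta_{c}|_{F_{1}}$ is invertible over $S_{c}$ for all $t\in[0,1]$.
\end{itemize}
Consider the forms
\begin{equation}\label{forms}
p(y)\,\phi_{c,\alpha}\otimes\psi_{1}\otimes\cdots\otimes\psi_{d}.
\end{equation}
Here $p$ is a homogeneous polynomial, $\psi_{i}=g_{c_{i}}$ for $i\notin\mathsf I$, and $\psi_{i}=g$ for $i\in\mathsf I$, with the possible exception of one index $i_{0}\in\mathsf I$ for which $\psi_{i_{0}}=g'_{c_{i_{0}}}$. These forms are regular on $\mathbf Y_{c}$. They satisfy (i) by (G1) and the choice of $s$.

By (G1) and (G2), the restriction of (\ref{forms}) to $F_{1}\cong F$ is $p(y)\phi_{c,\alpha}$ if there is no exceptional index, and $p(y)\sgn(y_{i_{0}})y_{i_{0}}^{s}\phi_{c,\alpha}$ otherwise. Its weight is $-q$ if $\deg p=q+a_{c,\alpha}$ in the first case, and if $\deg p=q+a_{c,\alpha}-s$ in the second. Over $S_{c}$, each component of $\theta$ can be written as $\sum_{\alpha}f_{\alpha}\phi_{c,\alpha}|_{F}$ with continuous functions $f_{\alpha}$. By Lemma \ref{approx}, for large $q$ these components are uniformly approximated, as closely as we wish, by sums of forms (\ref{forms}) of weight $-q$. This proves the claim.

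\medskip
\emph{Step 2: the new algebraic bundle.}
For $i\in\mathsf I$ and $c\in\mathsf Z$ define the divisors
\begin{align*}
\Delta&=\sum_{l\in\mathsf I}\ \sum_{m\text{ vertex}}D_{l,m},&
\Delta_{i}&=\sum_{m\text{ edge}}D_{i,m},\\
D'_{c}&=\sum_{l\notin\mathsf I}\ \sum_{m\neq c_{l}\text{ vertex}}D_{l,m},&
D''_{c}&=\sum_{l=1}^{d}\ \sum_{m\neq c_{l}\text{ edge}}D_{l,m}.
\end{align*}
The complement of $\mathbf Y_{c}$ is $\Delta\cup D'_{c}\cup D''_{c}$. Each of the bundles $\mathcal O(-\Delta)$, $\mathcal O(\Delta_{i})$, $\mathcal O(-D'_{c})$, $\mathcal O(D''_{c})$ has weight at most $-1$ at the fixed points on the respective divisor, and weight $0$ at the other fixed points. By (\ref{earlier}), the fixed points in $L'$ lie on $\Delta$. The points of $\mathsf Z$ lie on all $\Delta_{i}$ but not on $\Delta$, and those different from $c$ lie on $D'_{c}\cup D''_{c}$. Put
\begin{align*}
\mathcal C_{c}&=\bigl(\mathcal O\{-q\}\otimes\mathcal O(-2D'_{c}+n_{1}D''_{c}-n_{2}\Delta)\bigr)^{\oplus r},&\mathcal C&=\bigoplus_{c\in\mathsf Z}\mathcal C_{c},\\
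\mathcal R&=\mathcal E_{1}\otimes\mathcal O(-n_{3}\Delta),&\mathcal K&=\bigoplus_{i\in\mathsf I}\mathcal R\otimes\mathcal O(n_{4}\Delta_{i}).
\end{align*}
Let $\rho:\mathcal R\to\mathcal E_{1}$ and $\mu:\mathcal R\to\mathcal K$ be given by the canonical sections. We choose the integers $n_{1},\ldots,n_{4}\geq2$ successively, so large that the following hold.
\begin{itemize}
\item[($n_{1}$)] $\Theta=(\Theta_{c})$ is a regular morphism $\mathcal E_{1}\to\mathcal C$ on $\mathbf Y\setminus\Delta$. This is possible by (i), since regularity on a smooth scheme can be checked along divisors.
\item[($n_{2}$)] At each fixed point in $L'$, all weights of $\mathcal C$ are smaller than the highest weight of $\mathcal E_{1}$.
\item[($n_{3}$)] $\Theta\rho:\mathcal R\to\mathcal C$ is regular on $\mathbf Y$.
\item[($n_{4}$)] At each point of $\mathsf Z$, all weights of $\mathcal K$ are at most $-q-2$.
\end{itemize}
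At a fixed point in $L'$, the weights of $\mathcal K$ are also smaller than the highest weight of $\mathcal E_{1}$. At $c\in\mathsf Z$, the summand $\mathcal C_{c}$ has weight $-q$ and the other summands of $\mathcal C$ have weight at most $-q-2$.

The morphism $\rho$ is injective on the fibers outside $\Delta$, and $\mu$ is injective on the fibers outside $\bigcap_{i\in\mathsf I}\Delta_{i}$. These two closed sets are disjoint. Therefore
$$\mathcal E_{2}:=\operatorname{coker}\bigl((\rho,-\Theta\rho,\mu):\mathcal R\to\mathcal E_{1}\oplus\mathcal C\oplus\mathcal K\bigr)$$
is an algebraic bundle.

\medskip
\emph{Step 3: the new subbundle.}
The natural map $\iota:\mathcal E_{1}\to\mathcal E_{2}$ is injective on every fiber on which $\mu$ is injective. By (\ref{earlier}) this is the case over $O(L')$, and there we put $F_{2}=\iota(F_{1})$. At a fixed point in $L'$, the cokernel of $\iota$ is a quotient of $\mathcal C\oplus\mathcal K$. The weight estimates of Step 2 show that $F_{2}$ is the highest weight space at such a point.

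Let $c\in\mathsf Z$. Over $\mathbf Y_{c}$ the map $\rho$ is invertible, so
$$\mathcal E_{2}=\mathcal C\oplus\mathcal K=\mathcal C_{c}\oplus\mathcal N,$$
where $\mathcal C_{c}=\mathcal O\{-q\}^{\oplus r}$ and all weights of $\mathcal N$ at $c$ are at most $-q-2$. The $\mathcal C_{c}$-component of $\iota$ is $\Theta_{c}$. We put $F_{2}=\mathcal C_{c}$ on $\{y=0\}\subset O_{c}$. Then $F_{2}$ is defined on all of $O(L'')$, is invariant, and satisfies A).

We check that $F_{2}$ is of class $C^{1}$ along $\{y=0\}$. Choose a coframe of $\mathcal N$ at $c$. By invariance and by (ii), there is $\varepsilon>0$ such that the coframe is a basis on $\{|y||z|<\varepsilon\}$ and, on the part of this set where $y\neq0$, the bundle $F_{2}$ is the graph of a $C^{1}$ bundle map $\Psi:\mathcal C_{c}\to\mathcal N$. Let $\Psi_{\alpha}$ be the component of $\Psi$ along a form of the coframe. This form has weight $-q-a$ with $a\geq2$, and the invariance of $F_{2}$ gives
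$$\Psi_{\alpha}(y,z)=|y|^{a}\,\Psi_{\alpha}\bigl(y/|y|,\,|y|z\bigr).$$
Hence $\Psi_{\alpha}=O(|y|^{2})$ and $d\Psi_{\alpha}=O(|y|)$ as $y\to0$, locally uniformly in $z$. The extension of $\Psi$ by zero is therefore of class $C^{1}$.

It remains to prove B) over $L''$. Outside the balls $\{|y|<1\}\subset\sigma_{c}$ we have the isomorphism $\theta\iota^{-1}:F_{2}\to\eta$. Over each closed ball, the projection $F_{2}\to\mathcal C_{c}=\CC^{r}=\eta$ is an isomorphism, and it equals $\Theta_{c}\iota^{-1}$ on $S_{c}$. By (ii), the two isomorphisms are homotopic over $S_{c}$. They can thus be joined to an isomorphism over $L''$, which completes the induction.
\end{proof}

\section{Proof of our main result}\label{proof}

Fix $n$, and let $r$ and $j$ be as in (\ref{rank}). We first make all the choices which are independent of $M$. Distances in $\R^{d}$ refer to the maximum norm.

Every complex vector bundle of rank $r$ on an $n$-manifold is a pullback of the tautological bundle on the Grassmannian $\mathcal B$ of $r$-planes in $\CC^{r+n}$. Embed $\mathcal B$ in some $\R^{d}$ with $d\geq2n+2$. After a dilation and a translation, the points at distance at most $5$ from $\mathcal B$ lie in a tubular neighborhood of $\mathcal B$ and in $(0,2R)^{d}$, for some integer $R$. Let $L_{0}$ be the union of the cubes $\prod[2a_{i},2a_{i}+2]$, $a\in\Z^{d}$, which contain a point at distance at most $3$ from $\mathcal B$. The tautological bundle extends to a bundle $\eta_{0}$ on $L_{0}$.

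Let $\Gamma$ be the graph with vertices $0,2,\ldots,2R$ in which any two consecutive vertices are joined by two edges, one in each direction. Let $\varpi:|\Gamma|^{d}\to[0,2R]^{d}$ be the natural projection. Proposition \ref{fast}, applied to $L=\varpi^{-1}(L_{0})$ and $\eta=\varpi^{*}\eta_{0}$, gives a pair $(\mathcal E,F)$. Proposition \ref{cox} then gives $(G,\tau,V,A)$. We put
$$K:=G\ltimes V,\qquad e:=\dim_{\CC}A,\qquad k:=d+j+2e^{2}-1 .$$

Let $\mathcal S$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on the Grassmannian of complex subspaces of codimension $r$ in $A$. Let $Z$ be the total space of the holomorphic vector bundle
$$\End\mathcal Q\oplus\Hom(A,\mathcal S)\oplus\mathcal Q.$$
The tangent bundle of the Grassmannian is $\Hom(\mathcal S,\mathcal Q)$. So, as smooth complex vector bundles on $Z$,
\begin{equation}\label{TZ}
TZ\cong\mathcal Q\oplus\End A .
\end{equation}
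Fix a number $\kappa$ larger than twice the modulus of every weight of $\mathcal E$. We let $g\in G$ act on $Z$ by its natural action, followed by multiplication of the fibers by $e^{\kappa\tau(g)}$.

Now let $M$ be a closed $n$-manifold and let $J$ be a complex structure on the vector bundle $TM\oplus\R^{j}$. We write $\eta_{M}=(TM\oplus\R^{j},J)$.

\begin{lem}\label{base}
There are a path $\ell$ and an embedding $M\subset\R^{d}$ with a closed tubular neighborhood $W$ such that $\xi$ points strictly outwards along $\partial W$, $\ell(W)\subset L$, and $(\ell^{*}F)|_{M}\cong\eta_{M}$.
\end{lem}

\begin{proof}
Approximate a classifying map $M\to\mathcal B$ of $\eta_{M}$ by an embedding in $\R^{d}$, and take a tubular neighborhood within distance $1$ of $\mathcal B$. Then $\eta_{0}$ restricts to $\eta_{M}$ on $M$. Apply Proposition \ref{transverse} to a two-sided collar of the boundary of a smaller tubular neighborhood, taking for $\lambda$ a large odd integer. By isotopy extension, the dilated embedding has a closed tubular neighborhood $W$ along whose boundary $\xi$ points strictly outwards, and $\lambda^{-1}W$ lies within distance $1$ of $\mathcal B$.

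Let $\ell$ be a path which on $[2\lambda a,2\lambda(a+1)]$, for $0\leq a<R$, goes from the vertex $2a$ to the vertex $2a+2$ in $\lambda$ steps, back and forth along the two edges between them. For $x\in W$, the points $\varpi(\ell(x))$ and $x/\lambda$ are at distance at most $2$. The segment joining them therefore lies in $L_{0}$. Hence $\ell(W)\subset L$, and $\ell^{*}F\cong(\varpi\ell)^{*}\eta_{0}$ is isomorphic over $W$ to the pullback of $\eta_{0}$ by $x\mapsto x/\lambda$.
\end{proof}

We take the affine model $(G,\tau,V,\Omega)$ of this path and form $Y=(\Omega\times Z)/G_{0}$. From now on $\mathcal E=\underline A$ and $F$ denote the pullbacks along $\ell$. The subbundle $F$ is defined on an invariant open set containing $W$, and it is the highest weight space at every fixed point in $W$.

\begin{lem}\label{block}
There is a smooth embedding $f:M\times\mathbb D^{k+1}\to Y$ of codimension zero such that $\xi_{Y}$ points strictly outwards along its boundary and $f^{*}TZ\cong\eta_{M}\oplus\End A$ over $M\times\{0\}$.
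\end{lem}

\begin{proof}
A point of $Y$ over $x$ consists of a subspace $\mathcal S\subset\mathcal E_{x}$ of codimension $r$ and a vector in $\End\mathcal Q\oplus\Hom(\mathcal E_{x},\mathcal S)\oplus\mathcal Q$, where $\mathcal Q=\mathcal E_{x}/\mathcal S$. Let $Y'\subset Y$ be the invariant open set on which $F_{x}$ is defined and $\mathcal E_{x}=\mathcal S\oplus F_{x}$. On $Y'$ we have canonical isomorphisms $\mathcal Q\cong F$ and $\mathcal S\cong\mathcal E/F$. The complements of $F_{x}$ form an affine space over $\Hom(\mathcal E_{x}/F_{x},F_{x})$. A choice of a $C^{1}$ complement of $F$ thus gives a $C^{1}$ diffeomorphism of $Y'$ with the total space of
$$\mathcal V=\Hom(\mathcal E/F,F)\oplus\End F\oplus\Hom(\mathcal E,\mathcal E/F)\oplus F\ \cong\ F\oplus\End\mathcal E .$$
The flow of $\xi_{Y}$ is fiberwise affine on $\mathcal V$. Its linear part $\Phi_{t}$ is the natural flow, multiplied by $e^{\kappa t}$ on the last three summands. All weights of $\Phi_{t}$ at the fixed points in $W$ are positive. For the first summand this is property A) of Proposition \ref{fast}, and for the others it follows from the choice of $\kappa$.

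Choose a $C^{1}$ Hermitian metric $|\cdot|_{0}$ on $\mathcal V$ for which the weight spaces at these fixed points are orthogonal. The continuous quadratic form $b(v)=\frac{d}{dt}\big|_{t=0}|\Phi_{t}v|_{0}^{2}$ is positive definite near them. The function $u=-\sum_{i}\cos(\pi x_{i})$ satisfies $\xi(u)>0$ away from $\Z^{d}$. Since $W$ is compact, $b+a\,\xi(u)|\cdot|_{0}^{2}$ is positive definite over $W$ for a large constant $a$. So the metric $|\cdot|^{2}=e^{au}|\cdot|_{0}^{2}$ has positive definite derivative along $\Phi_{t}$ over $W$. The derivative of $|v|^{2}$ along the affine flow differs from this by a continuous term linear in $v$. Hence $\xi_{Y}(|v|^{2})>0$ over $W$ when $|v|$ is large.

Identify $W$ with the unit disc bundle in the normal bundle $\nu$ of $M$, and denote its points by $v'$. There is $0<\varepsilon<\frac12$ such that $\xi(|v'|^{2})>0$ for $1-2\varepsilon\leq|v'|^{2}\leq1$. After rescaling the metric of $\mathcal V$, we also have $\xi_{Y}(|v|^{2})>0$ for $|v|^{2}\geq1-2\varepsilon$. Let $\beta$ be a smooth function which vanishes on $(-\infty,1-2\varepsilon]$, has positive derivative elsewhere, and satisfies $\beta(1-\varepsilon)=1$. Put
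$$\tilde W=\{\beta(|v'|^{2})+\beta(|v|^{2})\leq1\}\subset\mathcal V|_{W}.$$
Along $\partial\tilde W$, both summands have non-negative derivative in the direction $\xi_{Y}$ and at least one has positive derivative. Thus $\xi_{Y}$ points strictly outwards.

The bundle $\mathcal V|_{W}$ is isometric to the pullback of $\mathcal V|_{M}$. This identifies $\tilde W$ with a compact, fiberwise star-shaped neighborhood of the zero section in $\nu\oplus\mathcal V|_{M}$, whose boundary is transverse to the rays. So $\tilde W$ is $C^{1}$ diffeomorphic to the unit disc bundle of $\nu\oplus\mathcal V|_{M}$. The bundle $\mathcal E$ is trivial, being defined on $\R^{d}$. By Lemma \ref{base},
$$\nu\oplus\mathcal V|_{M}\cong\nu\oplus TM\oplus\R^{j}\oplus\End A\cong\R^{k+1}.$$
We obtain a $C^{1}$ embedding $f$ with image $\tilde W$. The claim about $f^{*}TZ$ follows from (\ref{TZ}) and $\mathcal Q\cong F$. Both properties persist if we replace $f$ by a smooth embedding which is $C^{1}$-close to it.
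\end{proof}

By Lemma \ref{complexify}, the restriction of $f$ to $M\times\Sph^{k}$ defines an invariant complex structure $I$ on $K\times M\times\Sph^{k}$. It remains to control its homotopy class. Sending $\zeta$ to the outer unit normal gives the first of the isomorphisms
\begin{equation}\label{triv}
\mathfrak k\oplus T\Sph^{k}\cong\mathfrak k_{0}\oplus\R^{k+1}\cong\R^{j}\oplus\CC^{m},\qquad m=\dim V+e^{2}.
\end{equation}
For the second we fix any linear isomorphism, independently of $M$. Let $J_{0}$ be the standard complex structure of $\CC^{m}$.

\begin{lem}\label{homotopy}
The embedding $f$ can be chosen so that, under (\ref{triv}), $I$ is homotopic to $J\oplus J_{0}$ through invariant almost complex structures.
\end{lem}

\begin{proof}
The pullback $f^{*}I_{Y}$ is a complex structure on the bundle $TM\oplus\mathfrak k_{0}\oplus\R^{k+1}$ over $M\times\mathbb D^{k+1}$. It is homotopic to the pullback of its restriction $I_{0}$ to $M\times\{0\}$. The isomorphism of Lemma \ref{complexify} is the inclusion on $TM\oplus\mathfrak k_{0}\oplus T\Sph^{k}$ and sends $\zeta$ to a vector with positive radial component. It is therefore linearly homotopic, through isomorphisms, to the one given by (\ref{triv}). So $I$ is homotopic to the pullback of $I_{0}$.

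By Lemmas \ref{complexify} and \ref{block}, the complex bundle defined by $I_{0}$ is isomorphic to $\eta_{M}\oplus\CC^{m}$. This means that $I_{0}=g(J\oplus J_{0})g^{-1}$ for a real automorphism $g$ of the bundle $TM\oplus\mathfrak k_{0}\oplus\R^{k+1}$ over $M$. The inclusion $\mathrm O(k+1)\subset\mathrm{GL}_{N}(\R)$ is $k$-connected for $N\geq k+1$, and $\dim M\leq k$. Hence $g$ is homotopic to $\mathrm{Id}\oplus g'$ for a smooth map $g':M\to\mathrm O(k+1)$. Replace $f(p,v)$ by $f(p,g'(p)v)$. This replaces $I_{0}$ by $(\mathrm{Id}\oplus g')^{-1}I_{0}(\mathrm{Id}\oplus g')$, which is homotopic to $J\oplus J_{0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
The integer $k$ and the admissible group $K$ depend only on $n$. Hence so do the manifolds $C$ and $S$ of Proposition \ref{compact}. The product $P=\Sph^{k}\times C\times S$ is parallelizable, because $C\times S$ is parallelizable and has positive dimension. The structure $I$ proves the first claim, and the induced structure $\hat I$ on $M\times P$ proves the second.

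Let $n$ be even, so that $\R^{j}=\CC$. Then (\ref{triv}) defines an invariant almost complex structure $I'$ on $K\times\Sph^{k}$, and we put $J_{P}=\hat{I'}$. By Proposition \ref{compact} ii), the bundle $(TP,J_{P})$ is trivial. Given an almost complex structure $J$ on $M$, apply Lemma \ref{homotopy} to $(TM,J)\oplus\CC$. It yields an integrable $I$ which is homotopic to $J\oplus I'$ through invariant structures. By Proposition \ref{compact} i) and iii), the complex structure $\hat I$ is homotopic to $J\oplus J_{P}$.
\end{proof}

\subsection{Direct factors and stably parallelizable manifolds}\label{consequences}

\begin{proof}[Proof of Corollary \ref{main-cor}]
We may assume that $\dim M\geq1$. Theorem \ref{main-thm} shows that A) implies B). Taking $\mathfrak g=0$ shows that B) implies C). Lemma \ref{necessary} shows that C) implies A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{par-thm}]
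Put $d=n+1$. Let $(T,\tau,V,\Omega)$ be the affine model constructed in the proof of Proposition \ref{cox} for the graph with one vertex and one edge. Here $\dim T=d+1$ and $\dim V=2d$. The group $K=T\ltimes V$ is solvable of dimension $3n+4$. In Proposition \ref{compact} the group $C$ is trivial and $\dim S=(d+1)+6d=7n+8$.

If $M$ is stably parallelizable, then $TM\oplus\R$ is trivial. By Hirsch's theorem \cite{hirsch}, $M$ then immerses in $\R^{d}$ with trivial normal bundle. Proposition \ref{transverse} provides an immersion transverse to $\xi$. Lemma \ref{complexify}, with $Z$ a point, gives an invariant complex structure on $K\times M$, and Proposition \ref{compact} gives a complex structure on $M\times S$.

The last claim follows by applying this to the orthonormal frame bundle of a closed Riemannian manifold, which is closed and parallelizable.
\end{proof}

\appendix

\section{Appendix}

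\subsection{Linearization of polynomial matrices}

The next lemma is an equivariant form of Higman's trick \cite{higman}. Assumption \ref{rational} is in force.

\begin{lem}\label{linearize}
Let an admissible group $G$ act affinely on $V$, let $A'$ and $A$ be complex representations, and let $B:V\to\Hom(A',A)$ be an equivariant polynomial map. There are complex representations $\tilde A'$ and $\tilde A$, an equivariant affine map $\tilde B:V\to\Hom(\tilde A',\tilde A)$ and an equivariant polynomial map $p:V\to\Hom(\tilde A,A)$ with the following properties. For every $v$, the map $p(v)$ induces an isomorphism $\operatorname{coker}\tilde B(v)\to\operatorname{coker}B(v)$, and $\tilde B(v)$ is injective if $B(v)$ is.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the representation of $G$ on the complex-valued affine functions on $V$. Put $A^{(i)}=A\otimes\mathcal A^{\otimes i}$, and let $\mathrm{ev}_{v}:A^{(i)}\to A^{(i-1)}$ be the evaluation of the last factor at $v$. Choose $m\geq\max(1,\deg B)$. Multiplication identifies the symmetric tensors in $\mathcal A^{\otimes m}$ equivariantly with the polynomials of degree at most $m$. Hence $B(v)=\mathrm{ev}_{v}^{m}\circ b$ for a constant equivariant map $b:A'\to A^{(m)}$. Put
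$$\tilde A'=A'\oplus\bigoplus_{i=1}^{m}A^{(i)},\qquad\tilde A=\bigoplus_{i=0}^{m}A^{(i)}.$$
Define $\tilde B(v)$ to be $b$ on $A'$ and $\mathrm{Id}-\mathrm{ev}_{v}$ on $A^{(i)}$. Define $p(v)$ to be $\mathrm{ev}_{v}^{i}$ on $A^{(i)}$. Then $p(v)$ is surjective, $\tilde B(v)$ maps $\bigoplus_{i\geq1}A^{(i)}$ isomorphically onto $\ker p(v)$, and $p(v)\tilde B(v)=B(v)$ on $A'$. The claims follow.
\end{proof}

\subsection{Approximation on spheres}

\begin{lem}\label{approx}
Let $f$ be a continuous complex function on the unit sphere of $\R^{l}$, let $s\geq1$ be an integer and let $\varepsilon>0$. For every sufficiently large integer $N$ there are homogeneous polynomials over $\Q(\sqrt{-1})$, $p_{0}$ of degree $N$ and $p_{1},\ldots,p_{l}$ of degree $N-s$, such that on the sphere
$$\Bigl|f-p_{0}-\sum_{i=1}^{l}p_{i}\sgn(y_{i})y_{i}^{s}\Bigr|<\varepsilon .$$
\end{lem}

\begin{proof}
Say that a function $h$ has parity $N$ if $h(-y)=(-1)^{N}h(y)$. By the Weierstrass theorem, a continuous function of a given parity is a uniform limit of polynomials over $\Q(\sqrt{-1})$ of that parity. After multiplying its terms by powers of $|y|^{2}$, such a polynomial becomes homogeneous of any sufficiently large degree of that parity, without changing its values on the sphere.

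Fix the parity of $N$ and write $f=f'+f''$, where $f'$ has parity $N$ and $f''$ has parity $N+1$. The functions $h_{i}=\sgn(y_{i})y_{i}^{s}$ are continuous, have parity $s+1$ and have no common zero on the sphere. So $f''=\sum_{i}f_{i}h_{i}$, where $f_{i}=f''h_{i}/\sum_{m}h_{m}^{2}$ has parity $N-s$. We approximate $f'$ by $p_{0}$ and $f_{i}$ by $p_{i}$.
\end{proof}

\end{document}
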